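# The arctic curve and the Airy line ensemble for the domain-wall six-vertex model in the whole disordered phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the six-vertex model with domain wall boundary conditions and arbitrary weights with $-1<\Delta<1$. We prove the Colomo–Pronko arctic curve conjecture. We also prove that the paths near the curve, away from its four tangency points, converge to the Airy line ensemble. Both results were known for $\max(a,b)\le c$, where the model is stochastically monotone. We replace monotonicity by an inequality for a second-class particle and a path-switching argument. Combined with the theorem of Liao and Zhang, this settles both problems for the outer arctic curve for every $\Delta<1$.

## 1. Introduction

### 1.1 The model

A configuration on $\{1,\dots,N\}^2$ is a set of occupied edges forming $N$ edge-disjoint up-right paths. One path enters each row from the west, and one leaves each column to the north. A vertex has weight $a$ if it is empty or full, $b$ if one path goes straight through it, and $c$ if one path turns at it. The measure $\mathbb P_N$ is proportional to the product of the weights, and
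$$\Delta=\frac{a^2+b^2-c^2}{2ab}.$$

We resolve each full vertex into two turns and call it a *contact*. We extend the paths by rays to the west and north. In the coordinates $t=i+j$, $x=i-j$, they are functions $\gamma_1\ge\dots\ge\gamma_N$ of the time $t$, with steps $+1$ (east) and $-1$ (north). "Above" always means larger $x$. The path $\gamma_1$ bounds the frozen south-east corner, and
$$\gamma_1(t)\le\min(t,2N-t).\tag{1}$$

Reflections of the square, combined with complementation of edges, exchange the four corners and at most swap $a$ and $b$. So it suffices to treat one corner for all weights.

### 1.2 Previous results

Bleher and Fokin [BF] found the asymptotics of the partition function for $|\Delta|<1$, and Bleher and Liechty [BL] did so for $\Delta=1$. Colomo and Pronko [CP] conjectured the boundary of the frozen corners for all $|\Delta|<1$. Colomo and Sportiello [CS] rederived it by the heuristic tangent method. The following rigorous results are known.

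* At $\Delta=0$ the model is determinantal, and the boundary converges to the Airy process [J, FS].
* At $a=b=c$, Aggarwal [A] proved the arctic curve. Tracy–Widom limits were obtained in [ACJ, Li], and the Airy line ensemble in [L].
* Liao and Zhang [LZ] proved the arctic curve and the Airy line ensemble limit for $\max(a,b)\le c$. This is the strongest previous result. They list the rest of the disordered phase as open [LZ, §1.6].
* Gorin and Liechty [GL] described the four tangency points for all $\Delta<1$.

Bufetov [Bu] has also announced the limit shape of the height function for $\Delta\le\frac12$, $\Delta\neq-1$.

The condition $\max(a,b)\le c$ is exactly the condition for stochastic monotonicity [LT, Theorem 13.16], and it forces $\Delta\le\frac12$. In the $(a/c,b/c)$-plane the disordered phase is an infinite strip, and its monotone part is a bounded triangle.

### 1.3 Results

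For $|\Delta|<1$, rescale the weights so that
$$a=\sin(u+\eta),\quad b=\sin u,\quad c=\sin\eta,\qquad 0<u<L:=\pi-\eta .$$
Then $\Delta=\cos\eta$. Put $\alpha=\pi/L$ and
$$z(\zeta)=\frac{\sin\zeta}{\sin(\zeta+\eta)},\qquad \phi=(\log z)',\qquad y(\zeta)=\frac{\sin\alpha(\zeta-u)}{\sin\alpha\zeta},$$
$$\Phi_{X,Y}(\zeta)=\log\frac{y(\zeta)\sin\zeta}{\sin(\zeta-u)}-X\log z(\zeta)+Y\log z(\zeta-u).$$

The *Colomo–Pronko arc* is the curve $(X(\zeta),Y(\zeta))$, $u<\zeta<L$, defined by $\Phi_{X,Y}'(\zeta)=\Phi_{X,Y}''(\zeta)=0$. By Lemma 3 it is a graph $X-Y=g(X+Y)$ over an interval $(\tau_-,2-\tau_-)$, with $g''<0$. Outside this interval set $g(\tau)=\min(\tau,2-\tau)$.

At the point $\tau=X(\zeta)+Y(\zeta)$ define
$$\beta_+=\frac{z(u)}{z(\zeta)},\qquad \beta_-=z(u)z(\zeta-u),\qquad D=\frac{4(1-\beta_+)(1-\beta_-)(\beta_++\beta_-)}{(2-\beta_+-\beta_-)^3},$$
$$H_N=\Big(\frac{D^2N}{2|g''(\tau)|}\Big)^{1/3},\qquad T_N=\frac{2H_N^2}{D}.$$
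Let $(\mathcal A_k)_{k\ge1}$ be the stationary Airy line ensemble [CH1].

**Theorem 1.** *Let $a,b,c>0$ and $|\Delta|<1$.*

1. *In probability, $\sup_\tau|N^{-1}\gamma_1(N\tau)-g(\tau)|\to0$.*
2. *Let $\tau_N\to\tau\in(\tau_-,2-\tau_-)$, and put*
$$f_k^N(s)=\frac{\gamma_k(N\tau_N+sT_N)-Ng(\tau_N)-g'(\tau_N)\,sT_N}{H_N}.\tag{2}$$
*Then $(f^N_k(s))_{k\ge1}$ converges in law to $(\mathcal A_k(s)-s^2)_{k\ge1}$, locally uniformly in $(k,s)$.*

In particular, the frozen boundary has GUE Tracy–Widom fluctuations. The theorem is new whenever $\max(a,b)>c$, which includes all weights with $\frac12<\Delta<1$. Since $\Delta\le-1$ implies $\max(a,b)<c$, Theorem 1 and [LZ] together cover all $\Delta<1$. We make no claim about the height function inside the curve.

The range cannot be extended to $\Delta=1$. The next statement confirms the picture described heuristically in [BL].

**Proposition 2.** *If $a=b+c$, there is $K$ such that, with probability tending to one, every vertex with $|i-j|>KN^{3/4}$ has weight $a$.*

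### 1.4 Method and credit

The outer framework is that of [LZ], which builds on [CS]. One probes $\gamma_1$ with an extra path, evaluates the result by Izergin's determinant and a reference weight, applies the Aggarwal–Huang theorem, and removes a random shift by Rains's identity. Three ingredients are new.

* **A tagging inequality (§3).** For $a>c$ the paths attract each other. We show that they can nevertheless be recoloured so that every contact is a penalty.
* **A determinant comparison (§4)** valid for all $|\Delta|<1$.
* **A switching argument (§6)** which proves absence of contacts and tightness without any monotonicity of the lattice model.

Besides Izergin's formula, recalled in §5, and standard probabilistic facts, the proof of Theorem 1 uses two results.

**Theorem A** [AH]. *Let $(\mathcal L_k)_{k\ge1}$ be a line ensemble with the Brownian Gibbs property of variance $2$. Suppose that for each $\varepsilon>0$ there is $M$ with $\mathbb P(|\mathcal L_1(s)+s^2|\le\varepsilon s^2+M)\ge1-\varepsilon$ for all $s$. Then, in law, $\mathcal L_k(s)=\mathcal A_k(s)-s^2+\mathfrak l s+\mathfrak c$, with $(\mathfrak l,\mathfrak c)$ independent of $\mathcal A$.*

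**Theorem B** [J, FS]. *If $a=b$ and $\Delta=0$, then $(\gamma_1(N)-N/\sqrt2)/(2^{-5/6}N^{1/3})\Rightarrow\mathcal A_1(0)$.*

Constants $C$ may change from line to line and never depend on $N$.

## 2. Free walks and the arc

Divide all weights by $a$. Let $W(\pi)$ be the product along a path $\pi$ of $b/a$ for each straight vertex and $c/a$ for each turn. A configuration has weight
$$R^{\#\text{contacts}}\prod_kW(\gamma_k),\qquad R=a^2/c^2,\tag{3}$$
where only vertices of the square are counted. Put $R_+=\max(R,1)$.

For $u<\zeta<L$, the sine addition formula gives
$$1-\beta_+=\frac{c\sin(\zeta-u)}{a\sin\zeta},\qquad 1-\beta_-=\frac{c\sin(\zeta+\eta)}{a\sin(\zeta-u+\eta)},\qquad \frac{(1-\beta_+)(1-\beta_-)}{c^2}=\frac{\beta_+\beta_-}{b^2}.\tag{4}$$
So $\beta_\pm\in(0,1)$. The *$\zeta$-walk* repeats a step $\pm1$ with probability $\beta_\pm$ and otherwise turns. Its asymptotic variance per step is $D$, and its drift is
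$$d(\zeta)=\frac{\phi(\zeta-u)-\phi(\zeta)}{\phi(\zeta-u)+\phi(\zeta)}.$$
Its steps form a two-state Markov chain with positive transition probabilities. Hence it satisfies the invariance principle and the local limit theorem, and its bridges converge to Brownian bridges, locally uniformly in $\zeta$.

Let $\to_{ij}$ and $\uparrow_{ij}$ be the edges leaving $(i,j)$. For $w,v\in(u,L)$ define
$$h^-(\uparrow_{ij})=\frac{c\,z(w)^iz(w-u)^{-j}}{\sin w},\qquad h^-(\to_{ij})=\frac{c\,z(w)^iz(w-u)^{-j}}{\sin(w-u+\eta)},$$
$$h^+(\uparrow_{ij})=\frac{c\,z(v)^{N-i}z(v-u)^{j-N}}{\sin(v+\eta)},\qquad h^+(\to_{ij})=\frac{c\,z(v)^{N-i}z(v-u)^{j-N}}{\sin(v-u)}.$$
By (4), for a path $\pi$ from an edge $e$ to an edge $e'$:

* $W(\pi)h^+(e')/h^+(e)$ is the probability that the $v$-walk from $e$ follows $\pi$;
* $W(\pi)h^-(e)/h^-(e')$ is the probability that the $w$-walk run backwards from $e'$ follows $\pi$.

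Thus, when endpoints are fixed, $W$ in (3) may be replaced by the transition probabilities of any $\zeta$-walk. Also, up to bounded boundary factors, the walks are exponential tilts of one another by $e^{-\vartheta x}$, where
$$\vartheta(\zeta)=\tfrac12\log\big(z(\zeta)z(\zeta-u)\big).$$
Consequently $\partial d/\partial\vartheta=-D$.

**Lemma 3.** *The arc is smooth and joins $(\tau_-,0)$ to $(1,1-\tau_-)$, for some $\tau_-\in(0,1)$. Along it $\tau=X+Y$ increases, $g'=d$ and $g''<0$. It is invariant under $(X,Y)\mapsto(1-Y,1-X)$, and $\tau=1$ corresponds to $\zeta_*=(u+L)/2$. At the point with parameter $\zeta$,*
$$\Phi(w)-\Phi(\zeta)=\frac{D^2}{6|g''|}\big(\vartheta(w)-\vartheta(\zeta)\big)^3+O(|w-\zeta|^4).\tag{5}$$

*Proof.* Write $\Phi'=\Psi(\zeta)-X\phi(\zeta)+Y\phi(\zeta-u)$, where
$$\Psi(\zeta)=\cot\zeta-\cot(\zeta-u)-\alpha\cot\alpha\zeta+\alpha\cot\alpha(\zeta-u).$$
The formula $\cot\zeta=-\,\mathrm{p.v.}\int_{\mathbb R}e^{\zeta x}(e^{\pi x}-1)^{-1}dx$ gives
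$$\phi(\zeta)=\int e^{\zeta x}m(x)\,dx,\qquad \Psi(\zeta)=\int e^{\zeta x}m(x)\,q(e^{-ux})\,dx,\tag{6}$$
with
$$m(x)=\frac{e^{\eta x}-1}{e^{\pi x}-1},\qquad q(r)=\frac{r-1}{r^p-1}\in(0,1),\qquad p=L/u>1 .$$
We have
$$q''(r)=\frac{p\,r^{p-2}\,[(p-1)(r^{p+1}-1)-(p+1)(r^p-r)]}{(r^p-1)^3}.$$
For $r=e^{2s}$ the bracket is a positive multiple of $(p-1)\sinh(p+1)s-(p+1)\sinh(p-1)s$, which has the sign of $s$. So $q$ is strictly convex.

The function $\phi$ is strictly log-convex. Hence $\nu=\phi(\zeta)/\phi(\zeta-u)$ increases from $0$ to $\infty$ with $\nu'>0$, and the equations $\Phi'=\Phi''=0$ have a unique smooth solution $(X,Y)$.

These equations say that $k(x)=q(e^{-ux})-X+Ye^{-ux}$ is orthogonal to $1$ and $x$ for the weight $e^{\zeta x}m$. So $k$ has at least two sign changes. By convexity of $q$ it has exactly two, $x_1$ and $x_2$, with pattern $+,-,+$. Therefore
$$\Phi'''(\zeta)=\int(x-x_1)(x-x_2)\,k(x)\,e^{\zeta x}m(x)\,dx>0 .$$
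Differentiating the two equations along the arc gives $Y'=\nu X'$ and $\Phi'''=X'\nu'\phi(\zeta-u)$. Thus $X'>0$, $g'=(1-\nu)/(1+\nu)=d$, and $g''<0$.

The arc is the envelope of the lines $Y=\nu\,(X-\Psi/\phi)$. Both $\nu$ and $\Psi/\phi$ are analytic at $u$, where $\nu$ has a simple zero. So the arc starts at $(\tau_-,0)$ with $\tau_-=\Psi(u)/\phi(u)\in(0,1)$. The symmetry follows from $\phi(L-\zeta)=\phi(\zeta)$ and $\Psi(u+L-\zeta)=\Psi(\zeta)+\phi(\zeta-u)-\phi(\zeta)$.

Finally, $\Phi'(w)/\vartheta'(w)$ is the height above $(\tau,g(\tau))$ of the tangent line of slope $d(w)$. This height is $(d(w)-d(\zeta))^2/(2|g''|)+O(|w-\zeta|^3)$. Integrating in $\vartheta$ gives (5). ∎

The reflection $t\mapsto2N+2-t$ preserves $\mathbb P_N$, so we may work on the half $\zeta\ge\zeta_*$ of the arc. There $\beta_+\le\beta_-$.

## 3. The tagging inequality

An *ensemble* $\omega=(\gamma_1\ge\gamma_2\ge\cdots)$ is a finite family of edge-disjoint bi-infinite paths, identified with its set of edges. Fix $\zeta$ and a finite interval $J$ of integer times. We use the following notation.

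* $n_J(\omega)$ is the number of contacts between $\gamma_1$ and $\gamma_2$ at times in $J$.
* $\mathrm w_J(\omega)$ is the weight (3) of the vertices with times in $J$, with $W$ replaced by the transition probabilities of the $\zeta$-walk.
* $\Pi_J(\omega)$ is the set of up-right paths made of edges of $\omega$ that agree with $\gamma_1$ up to time $\min J$ and from time $\max J$ on.
* $Q_J^\sigma$ is the law during $J$ of the following walk, started on an edge outside an ensemble $\sigma$. At a vertex not on $\sigma$ it moves as the $\zeta$-walk. At a vertex on $\sigma$ it takes the outgoing edge not used by $\sigma$.

**Lemma 4.** *For each $\zeta_1\in[\zeta_*,L)$ there are $\delta,C>0$ and a compact neighbourhood $I\subset(u,L)$ of $[\zeta_*,\zeta_1]$ such that, for all $\zeta\in I$ and all $\omega$ and $J$,*
$$\mathrm w_J(\omega)\,e^{\delta n_J(\omega)}\le C\sum_{\pi\in\Pi_J(\omega)}\mathrm w_J(\omega\setminus\pi)\,Q_J^{\omega\setminus\pi}(\pi).\tag{7}$$

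*Proof.* In $\mathrm w_J$ a contact has weight $\kappa=R(1-\beta_+)(1-\beta_-)$. By (4) and Cauchy–Schwarz,
$$\frac{b+c}{a}\sqrt\kappa=\sqrt{\beta_+\beta_-}+\sqrt{(1-\beta_+)(1-\beta_-)}\le1 .$$
Since $\Delta<1$ implies $a<b+c$, we have $\kappa<1$.

**The tag.** Let a tag move along $\omega$, starting on $\gamma_1$ just before $J$. Its *rank* is the index of the path it is on. At a contact of $\gamma_j$ and $\gamma_{j+1}$, it moves from rank $j$ to $j+1$ with probability $p'=(1-\varepsilon)\beta_+$, and from rank $j+1$ to $j$ with probability $p=\beta_-$.

Deleting the trajectory $\pi$ of the tag leaves one path at that vertex:

| move of the tag | probability | weight of the remaining vertex |
|---|---|---|
| $j\to j+1$ | $p'$ | $\beta_+$ |
| $j\to j$ | $1-p'$ | $1-\beta_+$ |
| $j+1\to j$ | $p$ | $\beta_-$ |
| $j+1\to j+1$ | $1-p$ | $1-\beta_-$ |

Choose $\varepsilon$ small, and then $I$, so that the following hold on $I$ for some $\kappa_1,\rho<1$ and $\varepsilon_1>0$:

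* in each row, $\kappa$ times the probability is at most $\kappa_1$ times the weight;
* $p'/p\le\rho$;
* all four probabilities are at least $\varepsilon_1$.

If $\pi$ visits $\ell(\pi)$ contacts during $J$, then
$$\mathrm w_J(\omega)\,\mathbb P(\text{tag}=\pi)\,\kappa_1^{-\ell(\pi)}\le \mathrm w_J(\omega\setminus\pi)\,Q_J^{\omega\setminus\pi}(\pi).\tag{8}$$

**Return to rank one.** Let $P$ be the transition matrix of the rank over any time interval. We claim that
$$P(1,1)\ge\varepsilon_2:=\varepsilon_1(1-\rho).$$
Each one-step matrix is reversible for the measure $(p'/p)^j$. So $P(1,j)\le\rho^{j-1}\hat P(j,1)$, where $\hat P$ is the product of the same matrices in reverse order.

Run two independent reversed chains from ranks $1$ and $j>1$ until they first arrive at a common contact. Before then they keep their strict order, so the second chain cannot end at rank $1$ unless they meet. At the meeting, each exit has probability in $[\varepsilon_1,1]$ for both chains. Hence $\hat P(j,1)\le\hat P(1,1)/\varepsilon_1=P(1,1)/\varepsilon_1$. Summing the resulting bounds on $P(1,j)$ over $j$ proves the claim.

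**Conclusion.** Let $E$ be the event that the tag ends $J$ at rank $1$, that is, $\pi\in\Pi_J(\omega)$. By the claim, $\mathbb P(E)\ge\varepsilon_2$. For each contact of $\gamma_1$ and $\gamma_2$ in $J$, the probability that the tag visits it and $E$ occurs is at least $\varepsilon_2\varepsilon_1\varepsilon_2$. So $\mathbb E[\ell\mid E]\ge\varepsilon_1\varepsilon_2^2\,n_J$. Sum (8) over $\pi\in\Pi_J(\omega)$ and apply Jensen's inequality. ∎

## 4. A determinant comparison

Let $K_n(s_1,s_2)$ be the Schur complement of the upper left $n\times n$ block in
$$\begin{pmatrix}\big(\phi^{(i+j)}(u)\big)_{0\le i,j<n}&\big(\phi^{(i)}(u+s_2)\big)_{i<n}\\ \big(\phi^{(j)}(u+s_1)\big)_{j<n}&\phi(u+s_1+s_2)\end{pmatrix}.$$
Define $K_n^0$ in the same way from
$$\phi^0(\zeta)=\frac{\alpha}{\sin\alpha\zeta}=\int e^{\zeta x}m^0(x)\,dx,\qquad m^0(x)=\frac1{1+e^{Lx}} .$$
The confluent trigonometric Cauchy determinant gives
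$$K_n^0(w-u,L-v)=\frac{\alpha}{\sin\alpha(v-w)}\Big(\frac{y(w)}{y(v)}\Big)^n.\tag{9}$$
If $\Delta=0$, then $\phi=\phi^0$ and $K_n=K_n^0$.

**Lemma 5.** *There is $C$ such that $C^{-1}\le K_n/K_n^0\le C$ at $(w-u,L-v)$, for all $n$ and all distinct $w,v\in(u,L)$ with $w-v\le C^{-1}$.*

*Proof.* First let $s_1,s_2>0$ and $u+s_1+s_2<L$, which is the case $w<v$. Put $d\mu=e^{ux}m\,dx$. Let $\mathcal V$ be the Vandermonde determinant, and let $\mathcal E_s$ be the divided difference of $x\mapsto e^{sx}$ at $x_0,\dots,x_n$. By (6) and Andréief's identity,
$$K_n=\frac{\int_{x_0<\dots<x_n}\mathcal V^2\,\mathcal E_{s_1}\mathcal E_{s_2}\,d\mu^{\otimes(n+1)}}{\int_{x_1<\dots<x_n}\mathcal V^2\,d\mu^{\otimes n}} .$$

The function $V=\log(m/m^0)$ vanishes at $\pm\infty$, and $\int|V'|<\infty$. Replace $m$ by $e^{rV}m^0$, $0\le r\le1$. Let $\mathbb E'$ and $\mathbb E$ be the expectations defined by the numerator and the denominator. Then
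$$\partial_r\log K_n=\int V'(\xi)\,\big(\mathbb E'\#\{j:x_j>\xi\}-\mathbb E\,\#\{j:x_j>\xi\}\big)\,d\xi .$$

We show that the bracket lies in $[0,1]$. The density of $\mathbb E$ is log-supermodular on the ordered chamber, so it satisfies the FKG inequality [KR]. Divided differences of $e^{sx}$ are positive and increasing in each argument.

Under $\mathbb E'$, given $x_0$, the other points have density proportional to $\mathcal E_{s_1}\mathcal E_{s_2}\prod_{j>0}(x_j-x_0)_+^2$ with respect to $\mathbb E$. This function is increasing, so the bracket is at least $0$.

Given $x_n$, the corresponding function is $\mathcal E_{s_1}\mathcal E_{s_2}\prod_{j<n}(x_n-x_j)_+^2$. It is decreasing in each $x_j$, because
$$(x_n-x_j)\,\mathcal E_s=\mathcal E_s[\text{omit }x_j]-\mathcal E_s[\text{omit }x_n].$$
So the bracket is at most $1$. Therefore $|\log(K_n/K_n^0)|\le\int|V'|$.

Now let $w>v$. If $p_n$ are the orthonormal polynomials of $\mu$, then
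$$K_n-K_{n+1}=\int p_ne^{s_1x}d\mu\int p_ne^{s_2x}d\mu=\lim_{s\downarrow0}\frac{K_n(s_1,s)K_n(s,s_2)}{K_n(s,s)} .$$
The second equality holds because the component of $e^{sx}$ orthogonal to polynomials of degree below $n$ is asymptotic to a multiple of $s^np_n$. By the first case, $K_n-K_{n+1}$ and $K_n^0-K_{n+1}^0$ are positive and uniformly comparable. For small $w-v>0$, the numbers $-K_0$ and $-K_0^0$ are also positive and comparable. Summing these terms proves the lemma. ∎

## 5. Probing the outermost path

### 5.1 An exponential moment bound

Take distinct $w,v$ in the set $I$ of Lemma 4, and put $\epsilon=\vartheta(w)-\vartheta(v)$. By §2 there is a $\sigma$-finite measure $\mathcal M$ on bi-infinite paths such that the paths containing a given segment $\pi$ from $e$ to $e'$ have mass $h^-(e)W(\pi)h^+(e')$.

Fix a vertex $o=(NX,NY)$ and put $A=\mathcal M(o\in\pi)$. Let the *probe* $B$ have law $\mathcal M(\,\cdot\mid o\in\pi)$, independently of the configuration. It is a $v$-walk after $o$ and a backward $w$-walk before $o$. Set
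$$\chi=\max_t\big(\gamma_1(t)-B(t)\big)\in2\mathbb Z .$$

**Proposition 6.** *There is $C$ such that for all $N$, all $o$ and $0<|\epsilon|\le C^{-1}$,*
$$\mathbb E\,e^{\epsilon\chi}\le C\,e^{N(\Phi_{X,Y}(w)-\Phi_{X,Y}(v))}.$$
*If $\Delta=0$ and $\epsilon\downarrow0$, equality holds with $1+o(1)$ in place of $C$, uniformly in $N$.*

*Proof.* Give the vertex in row $j$ and column $i$ the weights of §1.3 with $u$ replaced by $\lambda_j+\xi_i$, and divide them by the $a$-weight of that vertex. Izergin's formula [I] for the partition function then reads
$$\hat Z=\frac{\prod_{i,j}\sin(\lambda_j+\xi_i)}{\prod_{i<j}\sin(\lambda_j-\lambda_i)\sin(\xi_j-\xi_i)}\,\det\big[\phi(\lambda_j+\xi_i)\big].$$
To our square, where $\lambda=u$ and $\xi=0$, add a row $0$ with $\lambda=w$ and a column $N+1$ with $\xi=L-v$. Then
$$\mathcal Z:=\frac{\hat Z_{N+1}}{\hat Z_N}=\sin(\eta+v-w)\Big(\frac{\sin w\,\sin(v-u+\eta)}{\sin(w-u)\sin(v+\eta)}\Big)^NK_N(w-u,L-v).$$
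The number $A$ is the sum of $h^-h^+$ over the two edges leaving $o$. Using (9), we obtain
$$\frac{(e^{-2\epsilon}-1)\,\mathcal Z}{A}=(1+O(\epsilon))\,\frac{K_N}{K_N^0}\,e^{N(\Phi(w)-\Phi(v))}.\tag{10}$$

**Removing the outermost path.** A configuration of the enlarged square consists of a configuration of the original square and one more path $\gamma_0\ge\gamma_1$. If $\gamma_0$ passes through the corner $(N+1,0)$, its weight is
$$\mathcal Z_{\rm cor}=\frac{c}{\sin(v-w)}\,z(w)^Nz(v-u)^{-N}.$$
Otherwise it enters the original square by an edge $e=\,\uparrow_{i0}$ and leaves by an edge $e'=\,\to_{Nj}$. Its weight is then $h^-(e)W(\gamma_0)h^+(e')R^{n}$, where $n$ counts its contacts. Let $\mathcal Z_c\ge0$ be the contribution to $\mathcal Z$ of the terms with $n\ge1$.

A path meets the quadrant $\{i\le N,\ j\ge1\}$ exactly when it uses an edge $\to_{Nj}$ with $j\ge1$. The masses $h^-h^+(\to_{Nj})$ form a geometric sequence. Summing it shows:

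* for $w<v$, the paths missing the quadrant have mass $\mathcal Z_{\rm cor}$;
* for $w>v$, the paths meeting the quadrant have mass $-\mathcal Z_{\rm cor}$.

Write $\pi>\gamma_1$ for strict inequality at all times. It follows that $\mathcal Z-\mathcal Z_c$ equals $\mathbb E\,\mathcal M(\pi>\gamma_1)$ for $w<v$. For $w>v$ it equals $-\mathcal H$, where $\mathcal H=\mathbb E\,\mathcal M(\pi\not>\gamma_1)<\infty$.

Raising paths by $2$ multiplies $\mathcal M$ by $e^{2\epsilon}$. So $\mathcal M=A\sum_{r\in2\mathbb Z}e^{\epsilon r}\,\mathrm{Law}(B+r)$, and in both cases
$$\mathcal Z=\frac{A\,\mathbb E\,e^{\epsilon\chi}}{e^{-2\epsilon}-1}+\mathcal Z_c .\tag{11}$$
For $\epsilon<0$ the proposition follows from (10), (11) and Lemma 5. For $\epsilon>0$ it suffices to show that $\mathcal Z_c=o(\mathcal H)$ as $\epsilon\downarrow0$, uniformly in $N$.

**Few contacts.** If $1\le n\le n_0$, then $\min(\gamma_0-\gamma_1)=0$. These terms contribute at most
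$$R_+^{n_0}A\,\mathbb Ee^{\epsilon\chi}=R_+^{n_0}(1-e^{-2\epsilon})\,\mathcal H .$$

**Many contacts.** If $n>n_0$, apply Lemma 4 with $\zeta=v$ to the enlarged configuration $\omega$. Take for $J$ the times between $e$ and $e'$. Each $\pi\in\Pi_J(\omega)$ stays in the original square during $J$, and $\sigma=\omega\setminus\pi$ is a domain-wall configuration of that square. The pair $(\sigma,\pi)$ determines $\omega$. Also $\pi$ visits a vertex of $\sigma$, namely the first contact of $\gamma_0$.

These terms therefore contribute at most
$$Ce^{-\delta n_0}\sum_\sigma\mathbb P_N(\sigma)\sum_{e}h^-(e)h^+(e)\,Q^\sigma(\text{the walk from }e\text{ visits }\sigma).$$
Until its first visit to $\sigma$, this walk is an ordinary $v$-walk. So the double sum is at most $\mathcal H$.

Let $\epsilon\downarrow0$ and then $n_0\to\infty$. ∎

### 5.2 Consequences on the Airy scale

From now on $\tau_N\to\tau\in[1,2-\tau_-)$, and $\zeta_N$ is the parameter of $\tau_N$. We write $f_k=f_k^N$. "Scaled" refers to the change of coordinates (2). The scaled $\zeta_N$-walk converges to Brownian motion of variance $2$, and the scaled arc converges to $-s^2$.

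**Lemma 7.** *For each $K$ there is $C$ such that, for large $N$ and all $x\ge0$,*
$$\mathbb P\Big(\sup_{s\in\mathbb R}\,(f_1(s)+K|s|)>x\Big)\le Ce^{-x^{3/2}/C}.$$

*Proof.* Let $t_0/N$ lie in a compact subset of $[1,2-\tau_-)$, with parameter $\zeta$. Take $o$ within $O(1)$ of the corresponding point of the dilated arc. Choose $w,v$ on either side of $\zeta$ with $\epsilon=\theta N^{-1/3}$, where $1\le\theta\le N^{1/3}/C$. By (5) and Proposition 6, $\mathbb Ee^{\epsilon\chi}\le Ce^{C\theta^3}$.

With probability at least $\frac12$, we have $B(t)\le Ng(t/N)+C\theta N^{1/3}$ for all $|t-t_0|\le N^{2/3}$. Since $B$ is independent of $\gamma_1$,
$$\mathbb P\Big(\max_{|t-t_0|\le N^{2/3}}\big(\gamma_1(t)-Ng(t/N)\big)>xN^{1/3}\Big)\le Ce^{C\theta^3-\theta x}.$$
The event is empty unless $x\le CN^{2/3}$. Taking $\theta$ to be a small multiple of $\sqrt x$ gives the bound $Ce^{-x^{3/2}/C}$. By reflection, the same bound holds on the other half of the arc.

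Take a compact subinterval of $(\tau_-,2-\tau_-)$ whose ends are close to $\tau_-$ and $2-\tau_-$. Over it the scaled arc lies below $-s^2/C$, so we can sum the bound over windows of length $N^{2/3}$. Outside it, (1) gives $f_1(s)\le-N^{1/3}|s|/C$. ∎

Fix a real $\theta\ne0$. Take $o$ within $O(1)$ of the base point, and choose $w,v$ with
$$\vartheta(w)-\vartheta(\zeta_N)=\vartheta(\zeta_N)-\vartheta(v)=\frac{\theta}{2H_N}.$$
The scaled probe $B_N$ converges to $\mathcal B(s)+\theta|s|$, where $\mathcal B$ is a two-sided Brownian motion of variance $2$. Put $\chi_N(\theta)=\chi/H_N=\sup_s(f_1-B_N)$. Proposition 6 and (5) give
$$\limsup_N\ \mathbb E\,e^{\theta\chi_N(\theta)}\le Ce^{\theta^3/12},\qquad C\text{ independent of }\theta.\tag{12}$$
The exponential martingale of the walk gives, for $\lambda>0$, $K>\lambda+|\theta|$ and large $N$,
$$\mathbb P\Big(\sup_s\,(-B_N(s)-K|s|)>x\Big)\le Ce^{-\lambda x}.\tag{13}$$

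We shall prove the following two statements by induction on $k$. Let $n_k(S)$ be the number of contacts of $\gamma_k$ and $\gamma_{k+1}$ at scaled times in $[-S,S]$.

> **(L$_k$)** For all $S,\varepsilon>0$ there is $M$ such that for large $N$, with probability at least $1-\varepsilon$, we have $f_k\ge-M$ somewhere in $[S,M]$ and somewhere in $[-M,-S]$.

> **(A$_k$)** For every $S$, $\mathbb P(n_1(S)=\dots=n_k(S)=0)\to1$. The family $(f_1,\dots,f_k)$ is tight for locally uniform convergence. In every subsequential limit, its value at each fixed time has a density on $\mathbb R^k$.

**Lemma 8.** *(L$_1$) holds.*

*Proof.* By (12), $\chi_N(-1)$ is bounded below in probability. By Lemma 7 and (13), $f_1(s)-B_N(s)\le U_N-|s|$ for all $s$, where $U_N$ is bounded above in probability. So the point at which $\chi_N(-1)$ is attained is tight, and $f_1$ is bounded below in probability there.

Thus $\max_{|s|\le M}f_1\ge-M$ with probability at least $1-\varepsilon/2$ for large $N$. Here $M$ is the same for all sequences $\tau_N\to\tau$. Apply this at the base points $\tau_N\pm(S+M)T_N/N$. These changes of base point shift the time and add to $f_1$ an affine function with bounded coefficients. ∎

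## 6. Switching: absence of contacts and tightness

**Proposition 9.** *(A$_{k-1}$) and (L$_k$) imply (A$_k$). Here (A$_0$) is empty.*

*Proof.* Fix $S,\varepsilon>0$ and put $S_{k+1}=S$. By the hypotheses, Lemma 7 and the inequalities $f_j\ge f_k$ for $j\le k$, we can choose successively $S_k<S_{k-1}<\dots<S_1$, and then $M\ge1$, so that the following event $\mathcal G$ has probability at least $1-\varepsilon$ for large $N$:

* $f_1\le M$ everywhere;
* for each $j\le k$, $f_j\ge-M$ somewhere in each half of $O_j=\{S_{j+1}+1\le|s|\le S_j\}$;
* $n_j(S_1+1)=0$ for all $j<k$.

Constants $C$ below may depend on these choices. The constant $\delta$ of Lemma 4 does not.

Let $B_1,\dots,B_k$ be $\zeta_N$-walks on the scaled interval $[-S_1-1,S_1+1]$, independent of each other and of the configuration $\omega$. Each starts at a uniform lattice point of scaled height in $[0,1]$, with a uniform first step. Call their common law $\mathbb Q$. Let $\mathcal T$ be the event that, in scaled coordinates and for all $j$:

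* $|B_j|<3M$ everywhere, and $B_j<-M$ on $O_j$;
* $B_j>M$ on $[-S_{j+1},S_{j+1}]$, and also $B_j>B_{j+1}$ there if $j<k$.

By the invariance principle, $\mathbb P(\mathcal T)\ge1/C$ for large $N$.

**Step 1: the switching map.** Suppose that $\mathcal G$ and $\mathcal T$ hold. Let $E_j$ be the closure of the component of $\{B_j>\gamma_j\}$ containing scaled time $0$. Then
$$[-S_{j+1},S_{j+1}]\subset\operatorname{int}E_j,\qquad E_j\subset[-S_j,S_j].$$
By parity, $B_j$ and $\gamma_j$ share a vertex at each end of $E_j$. Exchange them on $E_j$, for every $j\le k$, and call the result $(\omega',B')$.

The new paths $\gamma'_j\geq\gamma_j$ form a domain-wall configuration. Indeed, for $j<k$ we have $\gamma_j'=B_j>B_{j+1}=\gamma'_{j+1}$ on $E_{j+1}$. Elsewhere in the window, $\gamma_j'\ge\gamma_j>\gamma_{j+1}=\gamma'_{j+1}$. Inside $E_k$, the path $\gamma'_k$ is strictly above $\gamma_{k+1}$.

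The map is injective, because $\operatorname{int}E_j$ is the component of $\{\gamma'_j>B'_j\}$ containing scaled time $0$. It changes transition probabilities only at the $2k$ ends of the intervals, and it removes the contacts of $\gamma_k$ inside $E_k$. Hence
$$\mathbb P_N(\omega)\,R_+^{-n_k(S_k)}\prod_j\mathbb Q(B_j)\le C\,\mathbb P_N(\omega')\prod_j\mathbb Q(B_j').$$

On $[-S,S]$ we have $B'_j=\gamma_j$ and $\gamma'_{k+1}=\gamma_{k+1}$. Summing, we find that for every function $F\ge0$ of the paths restricted to $[-S,S]$,
$$\mathbb E\big[F(\gamma_1,\dots,\gamma_k,\gamma_{k+1})\,R_+^{-n_k(S_k)};\mathcal G\big]\le C\,\mathbb E\,F(B_1,\dots,B_k,\gamma_{k+1}).\tag{14}$$

**Step 2: switching a tagged path.** Let $J\subset\operatorname{int}E_k$ be an interval of integer times. Apply Lemma 4 on $J$ to the ensemble $(\gamma_k,\gamma_{k+1},\dots)$. Each term of (7) splits this ensemble into a path $\pi$, equal to $\gamma_k$ outside $J$, and an ensemble $\sigma$. Both lie weakly below $\gamma_k$, and hence strictly below $B_k$ inside $E_k$.

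Now exchange $B_k$ with $\pi$ on $E_k$, and exchange $B_j$ with $\gamma_j$ for $j<k$ as before. Then $\omega'=(\gamma'_1,\dots,\gamma'_k,\sigma)$ is a domain-wall configuration. The map $(\omega,B,\pi)\mapsto(\omega',B')$ is still injective: recover the $E_j$ as in Step 1, undo the exchanges, and take the union of $\sigma$ and $\pi$.

Write $n(\cdot)$ for the number of contacts of $\gamma_k$ and $\gamma_{k+1}$ in a set of times. Let $\mathbb Q^{\sigma,J}$ be the law $\mathbb Q$ with its transitions during $J$ replaced by $Q^\sigma_J$, and with the walk killed if it enters $J$ on an edge of $\sigma$. Using (7) inside $J$ and (3) outside it,
$$\mathbb P_N(\omega)\,e^{\delta n(J)}R_+^{-n(E_k\setminus J)}\prod_j\mathbb Q(B_j)\le C\sum_\pi\mathbb P_N(\omega')\,\mathbb Q^{\sigma,J}(B_k')\prod_{j<k}\mathbb Q(B_j').$$

The configuration $\omega'$ determines $\sigma$. For fixed $\omega'$ and $J$, the measure $\mathbb Q^{\sigma,J}$ has mass at most $1$. We sum the inequality for two choices of $J$.

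First take $J=\operatorname{int}E_k$. It has at most $N^2$ possible values, so
$$\mathbb E\big[e^{\delta n_k(S)};\mathcal G\big]\le CN^2.\tag{15}$$
Next take the deterministic interval $J=[-S,S]$. This gives
$$\mathbb E\big[e^{\delta n_k(S)}R_+^{-(n_k(S_k)-n_k(S))};\mathcal G\big]\le C.\tag{16}$$

**Step 3: there are $o(\log N)$ contacts.** Let $K_*$ be the infimum of the $K>0$ such that $\mathbb P(n_k(S)>K\log N)\to0$ for *every* $S$. Since $S$ and $\varepsilon$ were arbitrary, (15) shows that $K_*\le3/\delta$.

Put $\lambda=\log R_+$. By (16), outside an event of probability $\varepsilon+o(1)$,
$$(\delta+\lambda)\,n_k(S)\le\lambda\,n_k(S_k)+\log\log N .$$
Again $S$ and $\varepsilon$ are arbitrary, so $K_*\le\frac{\lambda}{\lambda+\delta}K_*$. Hence $K_*=0$.

**Step 4: there are no contacts.** In (14), let $F$ be the indicator that $\min(\gamma_k-\gamma_{k+1})=0$ over the integer times of $[-S,S]$. Given $\gamma_{k+1}$ and the steps of $B_k$, at most one starting height of $B_k$ makes $\min(B_k-\gamma_{k+1})=0$. So the right side of (14) is $O(N^{-1/3})$.

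By Step 3, $R_+^{n_k(S_k)}\le N^{1/6}$ with probability tending to one. Therefore
$$\mathbb P(n_k(S)>0)\le\varepsilon+o(1)+CN^{-1/6}.$$
Thus $\mathbb P(n_k(S)>0)\to0$ for every $S$.

**Step 5: tightness.** The event $\mathcal G\cap\{n_k(S_k)=0\}$ has probability at least $1-\varepsilon-o(1)$. By (14), the law of $(f_1,\dots,f_k)$ on $[-S,S]$, restricted to this event, is at most $C$ times the law of $k$ independent scaled walks. These converge to independent Brownian motions. This gives tightness and absolute continuity of all limits. ∎

The weights (3) have the following *resampling property*. Fix a time interval. Condition on everything except the top $k$ paths in that interval, and on the event that these paths have no contacts there. They are then independent bridges of the $\zeta_N$-walk, conditioned to be strictly ordered and strictly above $\gamma_{k+1}$. Under (A$_k$), for a bounded scaled interval, the no-contact event has probability tending to one.

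Lemma 8 and Proposition 9 give (A$_1$) for every sequence $\tau_N\to\tau$. It follows that
$$\lim_{M\to\infty}\ \sup_{s\in\mathbb R}\ \limsup_N\ \mathbb P\big(|f_1^N(s)+s^2|>M\big)=0.\tag{17}$$
Indeed, suppose not. Then there are $\varepsilon>0$, points $s_r$, and arbitrarily large $N_r$ with $\mathbb P(|f_1^{N_r}(s_r)+s_r^2|>r)>\varepsilon$. If $N_r$ grows fast enough, the base points $\tau_{N_r}+s_rT_{N_r}/N_r$ tend to $\tau$, and $f_1(0)$ is not tight along them. This contradicts (A$_1$).

The next argument, which uses the curvature of the top path, follows an idea of [CH2].

**Lemma 10.** *(A$_k$) implies (L$_{k+1}$).*

*Proof.* Fix $S$ and $\varepsilon$. Let $\mathcal U$ be the event
$$f_1(S+\ell)-\tfrac12\big(f_1(S)+f_1(S+2\ell)\big)\ge\ell^2/2 .$$
By (17), for large $\ell$ we have $\liminf_N\mathbb P(\mathcal U)\ge1-\varepsilon$.

For $k$ non-intersecting Brownian bridges on $[S,S+2\ell]$ with no floor, $\mathcal U$ has probability less than $\varepsilon$ when $\ell$ is large, uniformly in the endpoints. To see this, use the monotonicity of such bridges in their endpoints [CH1]. Raise the endpoints of the $j$th bridge to those of the first plus $(k-j+1)\sqrt\ell$. Affine invariance and scaling then show that the excess over the chord is of order $\sqrt\ell$. Fix such an $\ell$.

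By (A$_k$), with probability at least $1-\varepsilon$ the endpoints of $f_1,\dots,f_k$ lie in a compact set of strictly ordered vectors. Let $\mathcal D_M$ be the event that $f_{k+1}<-M$ throughout $[S,S+2\ell]$. On $\mathcal D_M$, as $N\to\infty$ and then $M\to\infty$, the resampled paths converge to non-intersecting Brownian bridges with no floor, uniformly on that compact set.

So for large $M$ we have $\limsup_N\mathbb P(\mathcal U\cap\mathcal D_M)\le2\varepsilon$, and hence $\limsup_N\mathbb P(\mathcal D_M)\le3\varepsilon$. Negative times are treated in the same way. ∎

By induction, (A$_k$) holds for all $k$.

## 7. Identification of the limit

Let $\mathcal L$ be a subsequential limit of $(f_k)_{k\ge1}$. At any fixed time its curves are almost surely distinct. So, given the data outside an interval and the curve $\mathcal L_{k+1}$, independent Brownian bridges satisfy the ordering constraints with positive probability. They touch a constraint without violating it with probability zero. The resampling property therefore passes to the limit, and $\mathcal L$ has the Brownian Gibbs property of variance $2$.

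By (17), Theorem A applies. Moreover, (17) and the stationarity of $\mathcal A$ force $\mathfrak l=0$. Thus
$$\mathcal L_k(s)=\mathcal A_k(s)-s^2+\mathfrak c,\qquad \mathfrak c\text{ independent of }\mathcal A .$$

Put $\mathcal P(s)=\mathcal A_1(s)-s^2$ and
$$\chi(\theta)=\sup_s\big(\mathcal P(s)-\mathcal B(s)-\theta|s|\big),$$
with $\mathcal B$ independent of everything else. Lemma 7 and (13) localize the supremum defining $\chi_N(\theta)$. So along the subsequence,
$$\chi_N(\theta)\Rightarrow\chi(\theta)+\mathfrak c.\tag{18}$$

We need the following form of Rains's identity [R] for both signs of $\theta$, so we include a proof.

**Lemma 11.** *For all real $\theta$, $\mathbb E\,e^{\theta\chi(\theta)}=e^{\theta^3/12}$.*

*Proof.* Apply what we have proved to $a=b$, $\Delta=0$, $\tau_N=1$. Here $g(1)=D=1/\sqrt2$ and $g''(1)=-\sqrt2$, so $H_N=2^{-5/6}N^{1/3}$. By Theorem B, $\mathcal A_1(0)+\mathfrak c$ has the law of $\mathcal A_1(0)$. Thus $\mathfrak c=0$ in this case.

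For $\theta>0$, Lemma 7 and (13) make $e^{\theta\chi_N(\theta)}$ uniformly integrable. The equality case of Proposition 6, together with (5) and (18), gives the identity for $\theta>0$.

It remains to show that the left side extends to an entire function. For integers $T\ge1$ put
$$Y_T=\sup_{|s|\le T}(\mathcal P-\mathcal B),\qquad G_T=\exp\Big(\tfrac\theta2\big(\mathcal B(T)+\mathcal B(-T)\big)-\tfrac12\theta^2T\Big),\qquad \psi_T(\theta)=\mathbb E\big[e^{\theta Y_T}G_T\big].$$

We have $\mathcal P(0)\le Y_T\le Y^*:=\sup_s(\mathcal P-\mathcal B+|s|)$. Both bounds have all exponential moments, by the Tracy–Widom tails and Lemma 7. So $\psi_T$ is entire. For real $\theta$, Girsanov's theorem and dominated convergence give $\psi_T(\theta)\to\mathbb Ee^{\theta\chi(\theta)}$.

By the martingale property,
$$\psi_{T+1}-\psi_T=\mathbb E\big[(e^{\theta Y_{T+1}}-e^{\theta Y_T})\,G_{T+1}\big].$$
The integrand vanishes unless $Y^*-\mathcal P(0)\ge T$. The probability of this event decays faster than any exponential in $T$, while $\|G_{T+1}\|_2\le e^{CT}$ for $\theta$ in a compact subset of $\mathbb C$. By Hölder's inequality, $\psi_T$ converges locally uniformly on $\mathbb C$. ∎

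**Proof of Theorem 1.** Return to general weights. By (12), (18), Fatou's lemma and Lemma 11,
$$\mathbb E\,e^{\theta\mathfrak c}\le C\qquad\text{for all real }\theta\ne0 .$$
Letting $\theta\to\pm\infty$ gives $\mathfrak c=0$ almost surely. This proves part 2 for $\tau\ge1$. The case $\tau<1$ follows by reflection, since $\mathcal A$ is reversible.

Part 2 gives $N^{-1}\gamma_1(N\tau)\to g(\tau)$ in probability for each $\tau\in(\tau_-,2-\tau_-)$. The path $\gamma_1$ is $1$-Lipschitz and satisfies (1), and $g$ attains the bound $\min(\tau,2-\tau)$ at both ends of this interval. So the convergence is uniform on $\mathbb R$, which is part 1. ∎

## 8. The critical line

**Proof of Proposition 2.** Let $a=b+c$. Independently at each vertex, join the four edges by a crossing with probability $b/a$, and by two turns with probability $c/a$. Declare occupied the $N$ strands that enter from the west. The probability of a configuration is then its weight divided by $a^{N^2}$.

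Hence $\mathbb P_N$ is this measure conditioned on all $N$ strands leaving to the north. That event has probability $Z_N/a^{N^2}$, where $Z_N$ is the partition function. The main theorem of [BL], with $a$ and $b$ exchanged, states that
$$Z_N/a^{N^2}\sim C\,N^{1/4}G^{\sqrt N}$$
for constants $C,G>0$. So the event has probability at least $e^{-C\sqrt N}$.

Before conditioning, each strand starts at a height $x\le0$ and reverses its step independently with probability $c/a$. Azuma's inequality, applied to the martingale part of this walk, shows that it exceeds height $r$ within $2N$ steps with probability at most $Ce^{-r^2/(CN)}$. Therefore
$$\mathbb P_N\big(\max\gamma_1>KN^{3/4}\big)\le CN\,e^{(C-K^2/C)\sqrt N},$$
which tends to $0$ for large $K$. So with high probability all vertices with $i-j>KN^{3/4}$ are empty.

Reflecting in the diagonal and complementing all edges preserves $\mathbb P_N$. This shows that with high probability all vertices with $j-i>KN^{3/4}$ are full. ∎
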